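\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=8em]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\pH}{{}^{p}\!\mathscr{H}}
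\newcommand{\git}{/\!/}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sp}{Sp}

\title[Sheaves with nilpotent singular support]{Sheaves with nilpotent singular support on representations of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
W.~Liu proved that the bi-orbital sheaves on a cyclically graded Lie algebra are the summands of parabolic inductions of bi-orbital supercuspidal sheaves. We extend this theorem to every representation $V$ of every connected complex reductive group $G$, and characterise the supercuspidal sheaves which occur. We also treat arbitrary singular supports: if a simple equivariant perverse sheaf is not parabolically induced, then the image of its singular support in $T^*V\git G$ has dimension exactly $\dim V-\dim G/Z$, where $Z$ is the largest central torus acting trivially. As an application, we give a microlocal parametrisation of the simple modules of the three-parameter affine Hecke algebra of type $C$ which is valid at roots of unity.
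\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Bi-orbital sheaves}

Let $H$ be a connected complex reductive group with a $\mathbb Z/m$-grading $\fh=\bigoplus_i\fh_i$ of its Lie algebra. A simple $H_0$-equivariant perverse sheaf on $\fh_d$ is \emph{bi-orbital} if its singular support consists of pairs of nilpotent elements. The main theorem of Liu \cite[Theorem C]{Liu} states that these sheaves are exactly the summands of parabolic inductions of bi-orbital supercuspidal sheaves. It implies the Deligne--Langlands correspondence at roots of unity announced by Grojnowski. Liu, Tsai, Vilonen and Xue \cite{LTVX} have since gone further. For $H$ semisimple and $d=1$, they show that a supercuspidal sheaf is bi-orbital if and only if $\dim\fh_1=\dim\fh_0$. They also show that the support of a cuspidal character sheaf has an image of dimension $\dim\fh_1-\dim\fh_0$ in $\fh_1\git H_0$.

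These proofs depend on the Lie bracket. They use the finiteness of the set of nilpotent orbits, the spiral induction of Lusztig--Yun \cite{LY} and, in \cite{Liu}, degenerate double affine Hecke algebras. The purpose of this article is to show that the statements hold for an arbitrary representation of a reductive group, where none of these tools is available.

\subsection*{Sheaf theory on a representation}

Let $G$ be a connected complex reductive group and $V$ a finite-dimensional representation of $G$. By a \emph{simple sheaf} on $V$ we mean a simple $G$-equivariant perverse sheaf. Its singular support lies in $E=T^*V=V\oplus V^*$. For a simple sheaf $\sF$, set
\[
r(\sF)=\dim\bigl(\SSup(\sF)\git G\bigr).
\]
We say that $\sF$ has \emph{nilpotent singular support} if $\SSup(\sF)$ lies in the null cone of $E$. For $(G,V)=(H_0,\fh_d)$ this is the bi-orbital condition (\S\ref{ss:graded}).

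A cocharacter $\lambda$ of $G$, with centraliser $L_\lambda$ and fixed subspace $V^\lambda$, defines functors of parabolic induction $\Ind_\lambda$ and restriction $\Res_\lambda$ between sheaves on $(L_\lambda,V^\lambda)$ and on $(G,V)$. We call $\lambda$ \emph{proper} if $(L_\lambda,V^\lambda)\ne(G,V)$. A simple sheaf is \emph{cuspidal} if it is not a constituent of any complex induced along a proper cocharacter. It is \emph{supercuspidal} if it is killed by $\Res_\lambda$ for every proper $\lambda$. Finally, let $Z=Z(G,V)$ be the largest central torus of $G$ acting trivially on $V$, and put
\[
\delta(G,V)=\dim V-\dim G+\dim Z .
\]
An orbit $Gv\subseteq V$ is \emph{distinguished} if $(G_v/Z)^\circ$ is unipotent.

\subsection*{Main results}

The first result makes no assumption on the singular support.

\begin{theointro}[= Theorem \ref{th:dim}]\label{A}
Every cuspidal sheaf $\sF$ on $V$ satisfies $r(\sF)=\delta(G,V)$.
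\end{theointro}

Thus there is no cuspidal sheaf when $\delta(G,V)<0$. When $\delta(G,V)=0$, cuspidal sheaves are very special.

\begin{theointro}[= Theorem \ref{th:super}]\label{B}
The following conditions on a simple sheaf $\sF$ are equivalent:
\begin{enumerate}
\item $\sF$ is cuspidal and has nilpotent singular support;
\item $\delta(G,V)=0$ and $\sF$ is the extension of a clean local system on a distinguished orbit;
\item $\delta(G,V)=0$ and $\sF$ is supercuspidal.
\end{enumerate}
\end{theointro}

We deduce the general form of Liu's theorem.

\begin{theointro}[= Theorem \ref{th:main}]\label{C}
A simple sheaf $\sF$ on $V$ has nilpotent singular support if and only if it is a direct summand of the perverse cohomology of $\Ind_\lambda\sS$, for some cocharacter $\lambda$ with $\delta(L_\lambda,V^\lambda)=0$ and some supercuspidal sheaf $\sS$ on $V^\lambda$. The triple $(L_\lambda,V^\lambda,\sS)$ is determined by $\sF$ up to conjugacy. There are only finitely many such $\sF$, and they are of geometric origin.
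\end{theointro}

It would not suffice to require that $\sF$ and its Fourier transform be supported on the null cones of $V$ and $V^*$. For $\C^\times$ acting on $\C^2$ by scalars, that condition is empty, while only two simple sheaves have nilpotent singular support.

Kato \cite{Kato} realised the affine Hecke algebra $\mathbb H$ of type $C_n^{(1)}$, with three parameters $q_0,q_1,q_2$, by means of an ``exotic'' representation $\mathbb V$ of $\Sp_{2n}$. He classified the simple $\mathbb H$-modules under hypotheses on the parameters, among them that $q_2$ is not a root of unity of order $\le 2n$. Theorem \ref{C} gives the analogue of Grojnowski's theorem for $\mathbb H$.

\begin{theointro}[= Theorem \ref{th:hecke}]\label{D}
Let $a=(s,q_0,q_1,q_2)\in\Sp_{2n}\times(\C^\times)^3$ be semisimple with $q_2\ne1$. The simple $\mathbb H$-modules with central character $a$ are in bijection with the simple $Z_{\Sp_{2n}}(s)$-equivariant perverse sheaves on $\mathbb V^a$ with nilpotent singular support.
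\end{theointro}

The proofs compare the $!$- and $*$-direct images of the constant sheaf under the map $G\times V\to V\times V$, $(g,v)\mapsto(gv,v)$. A compactification of $G$ shows that they differ by parabolically induced complexes. On the other hand, the $*$-direct image is governed by an algebra which acts on every equivariant $\mathscr D$-module. Theorem \ref{A} follows from a bound on its homological amplitude, and Theorem \ref{B} from its matrix coefficients. The model for the latter is the classical theorem that a cuspidal representation of a $p$-adic group has compactly supported matrix coefficients modulo the centre, and so splits off the Hecke algebra.

\subsection*{Related works}

For the adjoint representation, Theorems \ref{B} and \ref{C} belong to Lusztig's generalised Springer theory; see \cite{Lus84,Gun}. For graded Lie algebras, Theorem \ref{C} is due to Liu \cite{Liu}, Theorem \ref{B} for orbital sheaves is contained in \cite{Liu,LTVX}, and Theorem \ref{A} for character sheaves is \cite[Theorem A(1)]{LTVX}. The bi-orbital supercuspidal sheaves of that setting are listed in \cite{LVX}; we give no such list for general $V$. For quivers without loops, Theorem \ref{C} yields Lusztig's conjectural microlocal description of the canonical basis. This was established by Hennecart \cite{Hen} in affine type, and a proof for all such quivers was given by Fang \cite{Fang}. Our arguments use none of these results.

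Several ideas come from elsewhere. The comparison of the two direct images along the diagonal of a stack is the pseudo-identity of Drinfeld--Gaitsgory \cite{DG15}. Its relation to Serre duality and to the wonderful compactification appears in the work of Gaitsgory--Yom Din \cite{GY}. Degenerations of the graph of an action are used in \cite{DG14}, and Ben-Zvi--Ganev \cite{BZG} study the asymptotics of matrix coefficient $\mathscr D$-modules. Proposition \ref{pr:amplitude} is inspired by Van den Bergh's rigid dualising complexes \cite{VdB}, and by the relation between homological shifts and dimensions of supports in Bezrukavnikov--Losev \cite{BL}. The uniqueness in Theorem \ref{C} is the usual Mackey argument, of which Bu--Hennecart \cite{BH} give a general form.

\section*{Convention}

Varieties are defined over $\C$. Sheaves are algebraically constructible with complex coefficients, and $\DD$ is Verdier duality. A \emph{constituent} of a complex is a simple subquotient of one of its perverse cohomology sheaves $\pH^k$. As $G$ is connected, equivariant perverse sheaves form a full subcategory of all perverse sheaves, stable under subquotients. We write $\Hom^\bullet_G$ and $\Hom^\bullet$ for graded morphisms in the equivariant and the ordinary derived category. The vanishing of the latter implies that of the former, by the spectral sequence $\rH^\bullet_G(\mathrm{pt})\otimes\Hom^\bullet\Rightarrow\Hom^\bullet_G$. We use the covariant Riemann--Hilbert correspondence \cite{HTT}, and we set $\dim\emptyset=-\infty$.

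\section{Reminder on induction, restriction and singular supports}

\subsection{Parabolic induction and restriction}\label{ss:ind}

For a cocharacter $\lambda$ and a representation $R$ of $G$, we write $R_{\lambda>0}$, $R_{\lambda\ge0}$, etc.\ for the sums of the indicated weight spaces. Let $P_\lambda$ be the parabolic subgroup with Lie algebra $\fg_{\lambda\ge0}$, and consider the projection and the inclusion
\[
V^\lambda\xleftarrow{\ p\ }V_{\lambda\ge0}\xrightarrow{\ i\ }V .
\]
For $\sG\in\Db_{L_\lambda}(V^\lambda)$, the $P_\lambda$-equivariant complex $p^*\sG$ defines a $G$-equivariant complex on $G\times^{P_\lambda}V_{\lambda\ge0}$. Its direct image in $V$ is $\Ind_\lambda\sG$, shifted so that $\Ind_\lambda$ commutes with $\DD$. The left adjoint $\Res_\lambda$ equals $p_!i^*$ up to shift. Induction is transitive: if $\nu$ is a cocharacter of $L_\lambda$, then $\Ind_\lambda\Ind_\nu\cong\Ind_{k\lambda+\nu}$ for $k\gg0$.

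If $\sG$ is a simple sheaf, then $\Ind_\lambda\sG$ is a direct sum of shifted simple sheaves. This is the decomposition theorem for arbitrary semisimple perverse sheaves \cite{Moc}. The splitting holds in $\Db_G(V)$, by the relative hard Lefschetz theorem for an equivariant relatively ample class.

\begin{lemm}\label{le:unit}
If $\sF$ is a constituent of $\Ind_\lambda\sG$ for some complex $\sG$, then $\sF$ is a direct summand of $\Ind_\lambda\Res_\lambda\sF$. In particular, supercuspidal sheaves are cuspidal.
\end{lemm}

\begin{proof}
By d\'evissage we may take for $\sG$ a shifted simple sheaf such that $\sF$ is a direct summand of $\Ind_\lambda\sG$. The inclusion of this summand factors through the unit $\sF\to\Ind_\lambda\Res_\lambda\sF$.
\end{proof}

Replacing $G$ by $G/Z$ does not change the simple sheaves, the integer $\delta(G,V)$, or the notions of cuspidal, supercuspidal and distinguished. We may therefore assume $Z=1$ in the proofs of Theorems \ref{A} and \ref{B}. In that case every non-trivial cocharacter is proper.

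\subsection{Equivariant modules over the Weyl algebra}\label{ss:weyl}

Let $\W$ be the algebra of differential operators on $V$, filtered by order, and let $S=\gr\W=\C[E]$. We pass between left and right modules by transposition of operators. Let $\mu:\fg\to\W$ be the derivative of the action of $G$ on $\C[V]$. A $\W$-module is \emph{weakly equivariant} if it has a compatible rational action of $G$. It is \emph{equivariant} if, moreover, the derivative of this action is given by $\mu$. Simple sheaves correspond to simple equivariant regular holonomic modules.

For an irreducible representation $U$ of $G$, put $N_U=\Hom_G(U,N)$. A finitely generated weakly equivariant module $N$ has a $G$-stable good filtration, and $(\gr N)_U$ is a finitely generated $S^G$-module. Let $r_U(N)$ be the dimension of its support. This is the dimension of the characteristic variety of the $\W^G$-module $N_U$. Hence it does not depend on the filtration, and in a short exact sequence the middle value is the maximum of the other two. Since $\gr N$ is generated by finitely many isotypic components, the image in $E\git G$ of the characteristic variety of $N$ has dimension
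\[
r(N):=\max_U r_U(N).
\]

\begin{lemm}\label{le:adm}
Let $\sF$ be a simple sheaf and $N$ the corresponding module. The following are equivalent: $\sF$ has nilpotent singular support; $r(\sF)=0$; every $N_U$ is finite-dimensional.
\end{lemm}

\begin{proof}
The first condition implies the second, which is equivalent to the third. Assume the last two, and let $f\in S^G$ be non-constant and bihomogeneous. If $f$ has positive degree along the cotangent fibres, it vanishes on $\SSup(\sF)$, because it takes finitely many values on this conic set. Otherwise $f\in\C[V]^G$, and the Euler vector field $\mathrm{eu}\in\W^G$ satisfies $[\mathrm{eu},f]=(\deg f)f$. Then $f$ acts nilpotently on each finite-dimensional space $N_U$, so it vanishes on the support of $\sF$.
\end{proof}

\subsection{Singular supports}

\begin{prop}\label{pr:ss}
The functors $\Ind_\lambda$ and $\Res_\lambda$ preserve the nilpotency of singular supports.
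\end{prop}

\begin{proof}
The map $E^\lambda\git L_\lambda\to E\git G$ is finite by Luna's theorem \cite{Luna}. Hence the null cone of $(L_\lambda,E^\lambda)$ is the intersection of $E^\lambda$ with that of $(G,E)$.

The singular support of $i_*p^*\sG$ is the preimage of $\SSup(\sG)$ under $E_{\lambda\ge0}\to E^\lambda$. The complex $\Ind_\lambda\sG$ is the direct image under $G/P_\lambda\times V\to V$ of the locally trivial family of translates of $i_*p^*\sG$. So $\SSup(\Ind_\lambda\sG)\subseteq G\cdot\SSup(i_*p^*\sG)$ by \cite[Proposition 5.4.4]{KS}. This proves the assertion for induction.

For restriction, it suffices by duality to prove $\SSup(p_*i^!\sF)\subseteq\SSup(\sF)\cap E^\lambda$ for a simple sheaf $\sF$, with module $N$. Let $\mathfrak e\subset\W$ be spanned by the linear functions and the constant vector fields of positive $\lambda$-weight. Up to shift, $p_*i^!\sF$ corresponds to the Koszul complex of the commuting operators $\mathfrak e$ on $N$. This complex is graded by $\lambda$-weights, and is filtered in such a way that the associated graded complex is the Koszul complex of $\gr N$. The cohomology of the latter is a finitely generated module over $S/\mathfrak eS=\C[E_{\lambda\ge0}]$, supported on $\SSup(\sF)$. Each of its weight spaces is therefore finitely generated over $\C[E^\lambda]$. It is supported on $\SSup(\sF)\cap E^\lambda$, because $\SSup(\sF)$ is closed and $\lambda$-stable. Thus the induced filtration on each weight space of the Koszul cohomology of $N$ is good, and its associated graded module has the required support.
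\end{proof}

\section{Study of the graph of the action}\label{se:graph}

In this section we assume $Z=1$. Put $n=\dim V$ and $\gamma=\dim G$.

\subsection{Two kernels}

Let $\alpha:G\times V\to V\times V$ be the map $(g,v)\mapsto(gv,v)$, and let $p_1,p_2$ be the projections of $V\times V$. Consider the natural morphism
\[
\eta:\ \sK_!:=\alpha_!\C[n+\gamma]\longrightarrow\sK_*:=\alpha_*\C[n+\gamma].
\]
It is self-dual. It is also invariant under the exchange of the two factors, which lifts to the involution $(g,v)\mapsto(g^{-1},gv)$.

\begin{lemm}\label{le:kernel}
\leavevmode
\begin{enumerate}
\item We have $\sK_!\in{}^p\mathrm D^{\ge0}$ and $\sK_*\in{}^p\mathrm D^{\le0}$, and the image of $\pH^0(\eta)$ is semisimple.
\item For $\sG\in\Db_G(V)$, there are isomorphisms in $\Db(V)$
\[
p_{2!}(p_1^*\sG\otimes\sK_!)\cong p_{1!}(\sK_!\otimes p_2^*\sG)\cong\sG\otimes\rH^\bullet_c(G)[n+\gamma].
\]
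\end{enumerate}
\end{lemm}

\begin{proof}
The bounds in (i) hold because $\alpha$ is affine. The weights of $\pH^0\sK_!$ are at most $n+\gamma$, and those of $\pH^0\sK_*$ are at least $n+\gamma$. The image is thus pure, hence semisimple \cite[\S\S4.1, 5.3, 6]{BBD}. For (ii), use the projection formula and the isomorphism $\alpha^*p_1^*\sG\cong\alpha^*p_2^*\sG$ given by equivariance.
\end{proof}

\subsection{Contribution of the boundary}

Letting $G$ act on the second factor of $V\times V$ only, we obtain functors $\Ind_\lambda:\Db_{L_\lambda}(V\times V^\lambda)\to\Db_G(V\times V)$.

\begin{prop}\label{pr:boundary}
The cone of $\eta$ lies in the thick subcategory of $\Db(V\times V)$ generated by the complexes $\Ind_\lambda\sG$, with $\lambda$ non-trivial and $\sG\in\Db_{L_\lambda}(V\times V^\lambda)$.
\end{prop}

\begin{proof}
Choose a faithful representation $R$ of $G$. Let $\overline G$ be the closure of the image of
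\[
G\longrightarrow\mathbb P(\End R\oplus\C)\times\Gr(V\oplus V)\times\Gr(\fg\oplus\fg),\qquad
g\longmapsto\bigl([g:1],\ \{(gv,v)\}_{v\in V},\ \{(\Ad_g\xi,\xi)\}_{\xi\in\fg}\bigr).
\]
It is a projective $G\times G$-variety with an open orbit $j:G\hookrightarrow\overline G$. Every point of $\overline G$ is the limit of an element of $G(\C(\!(t)\!))$. By the Cartan decomposition, every orbit therefore contains a point $x_\lambda=\lim_{t\to0}\lambda(t)$, where $\lambda$ is a cocharacter of a fixed maximal torus $T$. The closure of $T$ has finitely many $T$-orbits, so $\overline G$ has finitely many orbits.

The tautological bundle of $\Gr(V\oplus V)$ gives a vector bundle $\rho:\mathcal V\to\overline G$ and a proper map $\overline\alpha:\mathcal V\to V\times V$ extending $\alpha$. By smooth base change,
\[
\Cone(\eta)\cong\overline\alpha_!\,\rho^*\Cone(j_!\C\to j_*\C)[n+\gamma].
\]
The last cone is equivariant and supported on $\overline G\setminus G$. It thus lies in the thick subcategory generated by the $!$-direct images of the constant sheaves on the spaces $(G\times G)/H$, where $H$ is the neutral component of the stabiliser of some $x_\lambda$ with $\lambda$ non-trivial. Fix such a $\lambda$, and let $\Gamma$ be the fibre of $\mathcal V$ at $x_\lambda$. It remains to show that the $!$-direct image of $\C$ under
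\begin{equation}\label{eq:stratum}
(G\times G)\times^H\Gamma\longrightarrow V\times V
\end{equation}
is induced along $\lambda$.

Taking the limit of the graphs of $\lambda(t)$, we find
\[
\Gamma=(V_{\lambda<0}\times0)\oplus\{(v,v):v\in V^\lambda\}\oplus(0\times V_{\lambda>0}).
\]
The same formula holds for $\fg$. The second projection of the corresponding subspace of $\fg\oplus\fg$ is $\fg_{\lambda\ge0}$, so $H\subseteq G\times P_\lambda$. Hence \eqref{eq:stratum} factors through $G\times^{P_\lambda}(V\times V_{\lambda\ge0})$. The first map of this factorisation is obtained by applying $G\times^{P_\lambda}(-)$ to the upper row of the $P_\lambda$-equivariant cartesian square
\[
\begin{array}{ccc}
(G\times P_\lambda)\times^H\Gamma&\longrightarrow&V\times V_{\lambda\ge0}\\
\big\downarrow&&\big\downarrow\\
(G\times P_\lambda)\times^H\bigl(\Gamma/(0\times V_{\lambda>0})\bigr)&\xrightarrow{\ \beta\ }&V\times V^\lambda.
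\end{array}
\]
The unipotent radical of $P_\lambda$ acts trivially on $V\times V^\lambda$, so the $P_\lambda$-equivariant complex $\beta_!\C$ comes from $\Db_{L_\lambda}(V\times V^\lambda)$. By base change, the direct image under \eqref{eq:stratum} is a shift of $\Ind_\lambda\beta_!\C$.
\end{proof}

\begin{coro}\label{co:boundary}
Let $\sF$ be a cuspidal sheaf.
\begin{enumerate}
\item For $\sG\in\Db(V)$, the sheaf $\sF$ is not a constituent of $p_{2!}(p_1^*\sG\otimes\Cone(\eta))$.
\item For a simple perverse sheaf $\sF'$, neither $\sF'\boxtimes\sF$ nor $\sF\boxtimes\sF'$ is a constituent of $\Cone(\eta)$.
\end{enumerate}
\end{coro}

\begin{proof}
The functor $p_{2!}(p_1^*\sG\otimes-)$ commutes with $\Ind_\lambda$, by base change and the projection formula. This gives (i). If $\sF'\boxtimes\sF$ were a constituent of the cone, it would be a direct summand of a complex induced along a non-trivial $\lambda$, by Lemma \ref{le:unit}. Restricting to $\{v\}\times V$, where $\sF'_v\ne0$, we would contradict the cuspidality of $\sF$. The other case follows by symmetry.
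\end{proof}

\subsection{The Hecke algebra}\label{ss:hecke}

We now describe the complex of $\W$-bimodules corresponding to $\sK_*$. The left action corresponds to the first factor of $V\times V$. Put $\W^e=\W\otimes\W^{\mathrm{op}}$.

Let $A=\C[G]\otimes\W$ be the space of regular maps $\varphi:G\to\W$. We think of $\varphi$ as the family of operators $\varphi(g)\circ g$ on $\C[V]$. For $w\in\W$ and $h\in G$, set
\[
(w\varphi)(g)=w\,\varphi(g),\quad(\varphi w)(g)=\varphi(g)\,g(w),\quad
(h\varphi)(g)=h\bigl(\varphi(h^{-1}g)\bigr),\quad(\varphi h)(g)=\varphi(gh^{-1}).
\]
We write $G_1$ and $G_2$ for the copies of $G$ acting on the left and on the right. Then $A$ is a weakly $G_1\times G_2$-equivariant $\W^e$-module. For $\xi\in\fg$, define an endomorphism of this $\W^e$-module by
\[
\nabla_\xi\varphi=\xi\varphi-\mu(\xi)\varphi,\qquad\text{that is,}\qquad
(\nabla_\xi\varphi)(g)=\tfrac{d}{dt}\big|_{t=0}\,\varphi(e^{-t\xi}g)-\varphi(g)\mu(\xi).
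\]
This is the derivative along $G$ of the family $\varphi(g)\circ g$, so $\nabla$ is a flat connection. It makes $A$ the $\mathscr D$-module on $G\times V\times V$ generated by the kernel of the operators $g$, which is the delta function of the graph of $\alpha$. Its relative de Rham complex along $G$ is the Chevalley--Eilenberg chain complex of $\nabla$. Consequently $\sK_*$ corresponds to
\[
C=\bigl[\,\Lambda^\gamma\fg\otimes A\to\cdots\to\fg\otimes A\to A\,\bigr],
\]
placed in degrees $[-\gamma,0]$. By Cartan's homotopy formula, the cohomology modules of $C$ are equivariant for $G_1$, and not only weakly so.

Integration over a maximal compact subgroup of $G$ makes $A$ a non-unital algebra, which acts on every weakly equivariant module $N$:
\[
(\varphi\psi)(g)=\int\varphi(h)\,(h\psi)(g)\,dh,\qquad\varphi\cdot x=\int\varphi(h)\,hx\,dh\quad(x\in N).
\]
This is the Hecke algebra of the pair $(\W,G)$, cf.\ \cite[Chapter I]{KV}. Set $\overline A=\rH^0(C)=A/\nabla_\fg A$.

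\begin{lemm}\label{le:ideal}
The space $\overline A$ is a quotient algebra of $A$, through which $A$ acts on every equivariant module. Every $\W^e$-submodule of $\overline A$ is a two-sided ideal.
\end{lemm}

\begin{proof}
A subspace of $A$ stable under $\W^e$ and $G_1\times G_2$ is a two-sided ideal, and $\nabla_\fg A$ is such a subspace. It kills equivariant modules, since $(\nabla_\xi\varphi)\cdot x=(\xi-\mu(\xi))(\varphi\cdot x)$. As $G$ is connected, it remains to see that both actions of $\fg$ on $\overline A$ are given by $\mu$. On the left this is the definition. On the right, write $\Ad_g\xi=\sum_ic_i(g)\xi_i$ in a basis of $\fg$. Then
\[
\varphi\xi-\varphi\mu(\xi)=\sum_ic_i\nabla_{\xi_i}\varphi=\sum_i\nabla_{\xi_i}(c_i\varphi),
\]
where the second equality holds because $\operatorname{tr}\operatorname{ad}(\Ad_g\xi)=0$.
\end{proof}

\section{Singular support of cuspidal sheaves}

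\subsection{The dimension formula}

\begin{theo}\label{th:dim}
Every cuspidal sheaf $\sF$ on $V$ satisfies $r(\sF)=\delta(G,V)$.
\end{theo}

We assume $Z=1$ and keep the notation of \S\ref{se:graph}. Let $M$ be a finitely generated weakly equivariant left $\W$-module. Let $C'$ be a bounded complex of weakly $G_1\times G_2$-equivariant $\W^e$-modules with finitely generated cohomology. Define
\[
Q(C',M)=\RHom_{\W^e}(C',M\otimes\W)^{G_1},\qquad X(C',M)=\RHom_\W\bigl(Q(C',M),\W\bigr).
\]
In $M\otimes\W$, the left copy of $\W$ and the group $G_1$ act on $M$, while the right copy of $\W$ and the group $G_2$ act on $\W$. Left multiplication on $\W$ makes $Q(C',M)$ a complex of weakly $G_2$-equivariant left modules. When its cohomology is finitely generated, $X(C',M)$ is a bounded complex of weakly $G_2$-equivariant right modules with finitely generated cohomology. It is covariant in $C'$.

\subsection{An amplitude estimate}

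The bimodule $A$ is the union of the finitely generated sub-bimodules $A_Y=\W Y\W$, where $Y$ runs over the finite-dimensional $G_1\times G_2$-stable subspaces of $\C[G]\otimes 1$. They are stable under $\nabla$. Below, the subscript $U$ refers to the action of $G_2$.

\begin{prop}\label{pr:amplitude}
The cohomology of $Q(A_Y,M)$ is finitely generated. If $Y_U=\C[G]_U$, then for every $k\in\mathbb Z$ we have
\[
r_U\bigl(\rH^{-k}X(A_Y,M)\bigr)\le k,\qquad\text{and}\qquad\bigl(\rH^{-k}X(A_Y,M)\bigr)_U=0\ \text{ if }k>r(M).
\]
\end{prop}

\begin{proof}
\emph{Step 1 (Rees modules).} Let $\mathbf W$ be the Rees algebra of $\W$. It is a graded $\C[\hbar]$-algebra with $\mathbf W/(\hbar-1)=\W$ and $\mathbf W/\hbar=S$. Both $\mathbf W$ and $\mathbf W^e=\mathbf W\otimes_{\C[\hbar]}\mathbf W^{\mathrm{op}}$ are noetherian of finite global dimension. Let $\mathbf M$ be the Rees module of a $G$-stable good filtration of $M$. Put
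\[
\mathbf A=\mathbf WY\mathbf W\subseteq\C[G]\otimes\mathbf W,
\]
so that $\mathbf A/(\hbar-1)=A_Y$. A subscript $0$ will denote reduction modulo $\hbar$; thus $M_0=\gr M$ and $A_0=\mathbf A/\hbar\mathbf A$. The $S\otimes S$-module $A_0$ has two properties.
\begin{itemize}
\item[(a)] It is killed by $f\otimes1-1\otimes f$ for every $f\in S^G$. Indeed, a lift of $f$ to $\mathbf W^G$ commutes with $Y$, and commutes with $\mathbf W$ modulo $\hbar\mathbf W$.
\item[(b)] If $Y_U=\C[G]_U$, then $(A_0)_U=S\otimes Y_U$ as a left $S$-module. Indeed, $G_2$ acts only on the first factor of $\C[G]\otimes\mathbf W$, and $\mathbf A$ contains $Y\otimes\mathbf W$.
\end{itemize}

\emph{Step 2 (finiteness).} Choose a finite resolution $\mathbf P\to\mathbf A$ by finitely generated projective graded weakly equivariant $\mathbf W^e$-modules. Its terms are direct summands of finite sums of shifts of modules $\mathbf W^e\otimes(U_1\boxtimes U_2)$. As $\mathbf A$ has no $\hbar$-torsion, $P_0$ resolves $A_0$. Set
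\[
\mathbf Q=\Hom_{\mathbf W^e}\bigl(\mathbf P,\ \mathbf M\otimes_{\C[\hbar]}\mathbf W\bigr)^{G_1}.
\]
The isotypic components of $\mathbf M$ are free over $\C[\hbar]$. So $\mathbf Q$ is a bounded complex of projective $\mathbf W$-modules whose grading is bounded below. Its specialisation at $\hbar=1$ is $Q(A_Y,M)$. Moreover,
\[
\rH^i(\mathbf Q)/\hbar\ \hookrightarrow\ \rH^i(Q_0)=\Ext^i_{S\otimes S}(A_0,M_0\otimes S)^{G_1}.
\]
The right-hand side is finitely generated over $S^G\otimes S$, and hence over $1\otimes S$ by (a). By the graded Nakayama lemma, $\rH^i(\mathbf Q)$ is finitely generated. This proves the first assertion.

It follows that $\mathbf Q$ is equivariantly homotopy equivalent to a bounded complex $\mathbf Q'$ of finitely generated graded projective modules. Let $\mathbf X=\Hom_{\mathbf W}(\mathbf Q',\mathbf W)$. The module $\rH^{-k}X(A_Y,M)=\rH^{-k}(\mathbf X)/(\hbar-1)$ has a $G_2$-stable good filtration whose associated graded module is a quotient of $\rH^{-k}(\mathbf X)/\hbar\subseteq\rH^{-k}(X_0)$. It is therefore enough to prove the two estimates for $\rH^{-k}(X_0)_U$.

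\emph{Step 3 (the commutative computation).} For every bounded complex $N$ of $G_2$-equivariant $S$-modules, there are homotopy equivalences
\begin{equation}\label{eq:repr}
\Hom_S(X_0,N)^{G_2}\simeq(N\otimes_SQ_0)^{G_2}\simeq\Hom_{S\otimes S}(P_0,M_0\otimes N)^{G_1\times G_2}.
\end{equation}
Choose a Noether normalisation $B=\C[f_1,\dots,f_b]\subseteq S^G$ and a bounded injective resolution $I$ of $B[b]$. The functor $N\mapsto N_U$, from equivariant $S$-modules to $B$-modules, has a right adjoint. It sends $I$ to the rational part of $\Hom_B(S\otimes U^*,I)$. Take this complex for $N$ in \eqref{eq:repr}. The left-hand side becomes $\RHom_B((X_0)_U,B[b])$. The counit $N_U\to I$ identifies the right-hand side with
\[
\Hom_{S\otimes B}\bigl((P_0)_U,\ M_0\otimes I\bigr)^{G_1}.
\]
This can be checked on a term $(S\otimes U_1)\boxtimes(S\otimes U_2)$, where it follows from the adjunction and the finite generation of $(S\otimes U_2)_U$ over $B$.

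Each $M_0\otimes I^j$ is injective over $B$. Each term of $(P_0)_U$ is a direct summand of a module induced from $B$ to $S\otimes B$. So there are no higher extensions between them, and the last complex computes $\RHom_{S\otimes B}((A_0)_U,M_0\otimes B[b])^{G_1}$. By (a) and (b), $(A_0)_U$ is the quotient of $S\otimes B\otimes Y_U$ by the $b$ elements $f_i\otimes1-1\otimes f_i$. These form a regular sequence both on $S\otimes B$ and on $M_0\otimes B$. The Koszul resolution now gives
\[
\RHom_B\bigl((X_0)_U,B[b]\bigr)\cong T,\qquad T:=\Hom_{G_1}(Y_U,M_0),
\]
with $T$ placed in degree $0$. The $B$-module $T$ is finitely generated, of dimension at most $r(M)$. By biduality,
\[
\rH^{-k}(X_0)_U\cong\Ext^{b-k}_B(T,B).
\]
As $B$ is a polynomial ring in $b$ variables, this module has dimension at most $k$, and it vanishes for $k>\dim T$.
\end{proof}

\begin{coro}\label{co:amplitude}
The cohomology of $Q(C,M)$ is finitely generated. We have $r(\rH^{-k}X(C,M))\le k$ for all $k$, and $\rH^{-k}X(C,M)=0$ for $k>r(M)+\gamma$.
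\end{coro}

\begin{proof}
The complex $C$ is the union of its subcomplexes $C_Y=\Lambda^\bullet\fg\otimes A_Y$. Its cohomology is holonomic, so it receives a quasi-isomorphism from a bounded complex of finitely generated projective weakly equivariant bimodules. This map factors through $C_Y$ for all large $Y$. For such $Y$, the complex $C$ is a direct summand of $C_Y$ in the derived category.

Fix $U$ and take $Y$ large enough that, in addition, $Y_U=\C[G]_U$. The term of $C_Y$ in degree $-i$, for $0\le i\le\gamma$, satisfies
\[
Q(\Lambda^i\fg\otimes A_Y,M)=Q(A_Y,\Lambda^i\fg^*\otimes M),\qquad r(\Lambda^i\fg^*\otimes M)=r(M).
\]
This gives the finiteness. It also shows that $\rH^{-k}X(C_Y,M)$ is an iterated extension of subquotients of the modules $\rH^{-(k-i)}X(A_Y,\Lambda^i\fg^*\otimes M)$. Proposition \ref{pr:amplitude} yields both estimates for the $U$-component, and $U$ is arbitrary.
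\end{proof}

\subsection{Proof of Theorem \ref{th:dim}}

Let $M$ be the module corresponding to $\DD\sF$, so that $r(M)=r(\sF)$. We first show that $X=X(C,M)$ corresponds to
\[
\Phi:=p_{2!}(p_1^*\sF\otimes\sK_*).
\]

The group $G_1$ acts trivially on $\Ext^\bullet_{\W^e}(\rH^iC,M\otimes\W)$. Indeed, since $M$ is equivariant, $\xi\in\fg$ acts through the endomorphism $\xi-\mu(\xi)$ of a projective resolution of $\rH^iC$. This endomorphism lifts zero, so it is null-homotopic. The invariants may therefore be omitted in the definition of $Q(C,M)$, and
\[
Q(C,M)\cong\RHom_{\W^e}(C,\W^e)\otimes^{\mathrm L}_\W M .
\]
This complex is obtained from $C$ and $M$ by duality, inverse image, tensor product and direct image. It is thus regular holonomic, and so is $X$.

For every complex $N$ of right modules we have $\RHom(X,N)\cong\RHom_{\W^e}(C,M\otimes N)$. If $N$ corresponds to $\sG\in\Db(V)$, the right-hand side equals
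\[
\RHom(\sK_*,\DD\sF\boxtimes\sG)\cong\RHom(p_1^*\sF\otimes\sK_*,p_2^!\sG)\cong\RHom(\Phi,\sG),
\]
by \cite[Proposition 3.4.4]{KS}. The Yoneda lemma shows that $X$ corresponds to $\Phi$.

By Corollary \ref{co:boundary}(i) and Lemma \ref{le:kernel}(ii), the multiplicity of $\sF$ in $\pH^{-k}\Phi$ is $\dim\rH_c^{n+\gamma-k}(G)$. The group $G$ is homeomorphic to the product of $\mathbb R^\gamma$ and a compact connected Lie group of dimension $\gamma$. So this multiplicity is $1$ for $k=n-\gamma$ and for $k=n$. Apply the first estimate of Corollary \ref{co:amplitude} to $k=n-\gamma$ and the second to $k=n$. We obtain
\[
r(\sF)\le n-\gamma\qquad\text{and}\qquad n\le r(\sF)+\gamma .
\]
Hence $r(\sF)=n-\gamma=\delta(G,V)$. \qed

\section{Supercuspidal sheaves}

\subsection{Characterisation}

A local system $\sL$ on an orbit $j:\rO\hookrightarrow V$ is \emph{clean} if $j_!\sL\to j_*\sL$ is an isomorphism.

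\begin{theo}\label{th:super}
The following conditions on a simple sheaf $\sF$ are equivalent:
\begin{enumerate}
\item $\sF$ is cuspidal and has nilpotent singular support;
\item $\delta(G,V)=0$ and $\sF\cong j_!\sL[\dim\rO]$ for a clean local system $\sL$ on a distinguished orbit $\rO$;
\item $\delta(G,V)=0$ and $\sF$ is supercuspidal.
\end{enumerate}
Only finitely many simple sheaves satisfy these conditions. For each of them, $\Hom^\bullet(\sF,\sG)$ and $\Hom^\bullet(\sG,\sF)$ vanish for every simple sheaf $\sG\not\cong\sF$.
\end{theo}

We again assume $Z=1$.

\subsection{Matrix coefficients}

\begin{prop}\label{pr:split}
Let $\sF$ be cuspidal with nilpotent singular support. There is a simple sheaf $\sF'$ such that $\sF\boxtimes\sF'$ is a direct summand of $\sK_!$ in $\Db(V\times V)$.
\end{prop}

\begin{proof}
Let $N$ be the module corresponding to $\sF$. Its isotypic components are finite-dimensional by Lemma \ref{le:adm}. The sum $N^\vee$ of their duals is a right $\W$-module. Every submodule of $N^\vee$ is $G$-stable, and is therefore the annihilator of a submodule of $N$. Hence $N^\vee$ is simple, and $N\otimes N^\vee$ is a simple bimodule.

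An element of $A$ kills all but finitely many isotypic components of $N$. The action of $\overline A$ on $N$ thus defines a morphism of bimodules
\[
u:\overline A\longrightarrow N\otimes N^\vee\subseteq\End_\C(N),
\]
which is non-zero, hence surjective. As $\overline A$ corresponds to the $G\times G$-equivariant perverse sheaf $\pH^0\sK_*$, the module $N^\vee$ corresponds to a simple sheaf $\sF'$. We regard $u$ as a surjection $\pH^0\sK_*\to\sF\boxtimes\sF'$, and write $J$ for its kernel.

We claim that $J$ has no constituent of the form $\sF\boxtimes\sF''$. By Corollary \ref{co:boundary}(ii), $u$ does not vanish on the image of $\pH^0(\eta)$. This image is semisimple by Lemma \ref{le:kernel}(i), so $u$ has a section. Thus $\overline A=J'\oplus J$ as bimodules. By Lemma \ref{le:ideal}, both summands are two-sided ideals, and $J'J\subseteq J'\cap J=0$. On the other hand, $J'N\ne0$ because $u(J')\ne0$. A constituent $N\otimes N''$ of $J$ would be a sum of copies of $N$ as a left $\overline A$-module, and would be killed by $J'$. This proves the claim.

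So $\sF\boxtimes\sF'$ is the only constituent of $\pH^0\sK_*$ with first factor $\sF$. The same holds for $\DD\sF$, which is also cuspidal with nilpotent singular support: $\pH^0\sK_*$ has only one constituent with first factor $\DD\sF$, and this constituent is a quotient. The image of $\pH^0(\eta)$ is self-dual, so this constituent is $\DD\sF\boxtimes\DD\sF'$. Dualising the quotient map, we obtain an injection $u':\sF\boxtimes\sF'\to\pH^0\sK_!$.

The composite $\pH^0(\eta)\circ u'$ is injective by Corollary \ref{co:boundary}(ii), and its image is not contained in $J$ by the claim. It follows that the composite
\[
\sF\boxtimes\sF'\xrightarrow{\ u'\ }\pH^0\sK_!\longrightarrow\sK_!\xrightarrow{\ \eta\ }\sK_*\longrightarrow\pH^0\sK_*\xrightarrow{\ u\ }\sF\boxtimes\sF'
\]
is an isomorphism. The unlabelled arrows are the truncation maps provided by Lemma \ref{le:kernel}(i).
\end{proof}

\subsection{Proof of Theorem \ref{th:super}}

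Assume (i), and let $\sF'$ be as in Proposition \ref{pr:split}. Since $\sK_!$ has finitely many constituents, there are finitely many possibilities for $\sF$.

We next prove the orthogonality. By Lemma \ref{le:kernel}(ii), for every $\sG\in\Db_G(V)$,
\[
\sF\otimes\rH^\bullet_c(V,\sF'\otimes\sG)\quad\text{is a direct summand of}\quad\sG\otimes\rH^\bullet_c(G)[n+\gamma].
\]
The space $\rH^\bullet_c(V,\sF'\otimes\sG)$ is dual to $\Hom^\bullet(\sG,\DD\sF')$. Taking $\sG=\DD\sF'$ shows that $\DD\sF'\cong\sF$. We then see that $\Hom^\bullet(\sG,\sF)=0$ whenever $\sF$ is not a constituent of $\sG$. The same argument for $\DD\sF$ gives $\Hom^\bullet(\sF,\sG)=0$ for such $\sG$. For $\lambda$ proper, this applies to $\sG=\Ind_\lambda\Res_\lambda\sF$, and yields $\Res_\lambda\sF=0$ by adjunction. So $\sF$ is supercuspidal.

We prove (i) $\Rightarrow$ (ii). Theorem \ref{th:dim} gives $\delta(G,V)=0$. Choose $v$ with $\sF'_v\ne0$ and put $\rO=Gv$. The restriction of $\sK_!$ to $V\times\{v\}$ has zero stalks outside $\rO$, and it has $\sF\otimes\sF'_v$ as a direct summand. Hence $\sF\cong j_!\sL[\dim\rO]$ for a local system $\sL$ on $\rO$. Likewise $\DD\sF$ is the extension by zero from an orbit. This orbit is $\rO$, since $\sF$ and $\DD\sF$ have the same support. Therefore $\sL$ is clean.

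Suppose that a non-trivial cocharacter $\lambda$ fixes $v$. The stalk of $\Res_\lambda\sF$ at $v$ is, up to shift,
\[
\rH^\bullet_c\bigl(\rO\cap(v+V_{\lambda>0}),\sL\bigr).
\]
The only fixed point of $\lambda$ on this variety is $v$, so the Euler characteristic of this cohomology is the rank of $\sL$. This contradicts supercuspidality. Thus $G_v$ contains no non-trivial torus, and $\rO$ is distinguished.

We prove (ii) $\Rightarrow$ (iii). As $\sF$ is extended by zero from $\rO$ and $G_v^\circ$ is unipotent, $\Hom^\bullet_G(\sF,\sG)$ is finite-dimensional for every $\sG\in\Db_G(V)$. By adjunction, $\Hom^\bullet_{L_\lambda}(\Res_\lambda\sF,\Res_\lambda\sF)$ is finite-dimensional as well. The sheaf $\sF$ is pure, since $\sL$ has finite monodromy. By Braden's theorem \cite{Bra}, hyperbolic restriction preserves purity. Applying it to finite-dimensional approximations of the Borel construction for $L_\lambda$, we find that $\Res_\lambda\sF$ is a sum of shifted simple sheaves in $\Db_{L_\lambda}(V^\lambda)$.

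Now let $\lambda$ be non-trivial and let $\sG$ be any simple sheaf on $V^\lambda$. The group $\C^\times$ acts trivially on $V^\lambda$ through $\lambda$, so
\[
\Hom^\bullet_{\C^\times}(\sG,\sG)=\rH^\bullet_{\C^\times}(\mathrm{pt})\otimes\Hom^\bullet(\sG,\sG).
\]
Choose a character of $L_\lambda$ which is non-trivial on the central cocharacter $\lambda$. Its Chern class is not nilpotent in this ring, so it is not nilpotent in $\Hom^\bullet_{L_\lambda}(\sG,\sG)$. The latter space is thus infinite-dimensional. Hence no shift of $\sG$ is a summand of $\Res_\lambda\sF$, and $\Res_\lambda\sF=0$.

Finally, (iii) $\Rightarrow$ (i) follows from Lemma \ref{le:unit}, Theorem \ref{th:dim} and Lemma \ref{le:adm}. \qed

\section{Characterisation of sheaves with nilpotent singular support}

\subsection{Main theorem}

We no longer assume $Z=1$.

\begin{defi}
A \emph{nilpotent supercuspidal support} is a triple $\zeta=(L,V',\sS)$, where $(L,V')=(L_\lambda,V^\lambda)$ for some cocharacter $\lambda$, where $\delta(L,V')=0$, and where $\sS$ is a supercuspidal sheaf on $V'$. We let $\Pi_\zeta$ be the set of constituents of the complexes $\Ind_\lambda\sS$, for all $\lambda$ with $(L_\lambda,V^\lambda)=(L,V')$.
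\end{defi}

By the decomposition theorem, these constituents are direct summands up to shift.

\begin{theo}\label{th:main}
Let $V$ be any representation of a connected reductive group $G$.
\begin{enumerate}
\item A simple sheaf has nilpotent singular support if and only if it belongs to $\Pi_\zeta$ for some nilpotent supercuspidal support $\zeta$.
\item If $\zeta$ and $\zeta'$ are not $G$-conjugate, then $\Hom^\bullet_G(\sF,\sF')=0$ for $\sF\in\Pi_\zeta$ and $\sF'\in\Pi_{\zeta'}$. In particular, $\Pi_\zeta$ and $\Pi_{\zeta'}$ are disjoint.
\item There are finitely many simple sheaves with nilpotent singular support, and they are of geometric origin.
\end{enumerate}
\end{theo}

\subsection{Proof of Theorem \ref{th:main}}

We prove (i). The elements of $\Pi_\zeta$ have nilpotent singular support by Theorem \ref{th:super} and Proposition \ref{pr:ss}. Conversely, let $\sF$ have nilpotent singular support. We argue by induction on $\dim G+\dim V$. If $\sF$ is cuspidal, take $\zeta=(G,V,\sF)$ and apply Theorem \ref{th:super}. Otherwise, by Lemma \ref{le:unit}, there are a proper $\lambda$ and a constituent $\sG$ of $\Res_\lambda\sF$ such that $\sF$ is a constituent of $\Ind_\lambda\sG$. By Proposition \ref{pr:ss}, $\sG$ has nilpotent singular support. By the induction hypothesis, a shift of $\sG$ is a direct summand of $\Ind_\nu\sS$, for a nilpotent supercuspidal support of $(L_\lambda,V^\lambda)$. The transitivity of induction concludes the argument.

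We prove (ii). Write $\zeta=(L_\lambda,V^\lambda,\sS)$ and $\zeta'=(L_\nu,V^\nu,\sS')$, and suppose that $\Hom^\bullet(\Ind_\lambda\sS,\Ind_\nu\sS')\ne0$. The dual space is $\rH^\bullet_c(V,\Ind_\lambda\sS\otimes\Ind_\nu\DD\sS')$. It is the cohomology of a complex on the fibre product over $V$ of $G\times^{P_\lambda}V_{\lambda\ge0}$ and $G\times^{P_\nu}V_{\nu\ge0}$. Some fibre of the projection to $G/P_\lambda\times G/P_\nu$ must therefore have non-zero cohomology. After conjugating $\zeta$ and $\zeta'$, we may assume that it is the fibre at the base point. The group $P_\lambda\cap P_\nu$ contains a maximal torus of $G$. Conjugating further by $P_\lambda$ and $P_\nu$ respectively, we may assume that $\lambda$ and $\nu$ commute. The fibre is then
\[
(V^\lambda\cap V^\nu)\oplus(V^\lambda)_{\nu>0}\oplus(V^\nu)_{\lambda>0}\oplus(V_{\lambda>0}\cap V_{\nu>0}).
\]
By the K\"unneth formula, its cohomology is a shift of
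\[
\rH^\bullet_c\bigl(V^\lambda\cap V^\nu,\ \Res_\nu\sS\otimes\Res_\lambda\DD\sS'\bigr).
\]
Condition (i) of Theorem \ref{th:super} is stable under duality, so both $\sS$ and $\DD\sS'$ are supercuspidal. It follows that $\nu$ is not proper for $(L_\lambda,V^\lambda)$, and that $\lambda$ is not proper for $(L_\nu,V^\nu)$. Thus $(L_\lambda,V^\lambda)=(L_\nu,V^\nu)$ and $\Hom^\bullet(\sS,\sS')\ne0$. Theorem \ref{th:super} gives $\sS\cong\sS'$, so $\zeta$ and $\zeta'$ are conjugate.

We prove (iii). There are finitely many quadruples $(P_\lambda,V_{\lambda\ge0},L_\lambda,V^\lambda)$ up to conjugacy. By Theorem \ref{th:super}, each of them carries finitely many sheaves $\sS$, and each $\sS$ is the intersection complex of a local system with finite monodromy. \qed

\section{Applications}

\subsection{Graded Lie algebras}\label{ss:graded}

We explain how the theorems specialise to $(G,V)=(H_0,\fh_d)$, where $V^*=\fh_{-d}$. The singular support of an equivariant sheaf consists of commuting pairs $(x,y)$. Suppose that $y$ is nilpotent. The graded Jacobson--Morozov theorem \cite[\S2.3]{LY} gives a cocharacter of $G$ for which $y$ has weight $2$ and the centraliser of $y$ has non-negative weights. Hence $(x,y)$ and $(x,0)$ have the same image in $E\git G$.

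It follows that a simple sheaf is bi-orbital if and only if it has nilpotent singular support in our sense. It also follows that $r(\sF)=\dim(\operatorname{supp}\sF\git G)$ for a character sheaf $\sF$. Theorem \ref{th:dim} thus extends \cite[Theorem A(1)]{LTVX} from character sheaves to all simple sheaves on $\fh_d$.

In Theorem \ref{th:main}, we may perturb $\lambda$ to a generic cocharacter of the torus $Z(L_\lambda,V^\lambda)$ without changing $\Ind_\lambda$. A cocharacter of $L_\lambda$ is then proper exactly when it is not central in $Z_H(\lambda)$. So $\sS$ is supercuspidal for $Z_H(\lambda)$ in the sense of \cite{Liu}, and we recover \cite[Theorem C]{Liu}.

\subsection{Connected stabilisers}

Call $\lambda$ \emph{regular} if $L_\lambda$ is a torus and $V^\lambda=0$. For such $\lambda$, let $\pi_\lambda:G\times^{P_\lambda}V_{\lambda>0}\to V$ be the action map.

\begin{coro}\label{co:connected}
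Suppose that every point of the null cone of $V$ has a connected stabiliser. Then the simple sheaves with nilpotent singular support are exactly the constituents of the complexes $\pi_{\lambda*}\C$ with $\lambda$ regular.
\end{coro}

\begin{proof}
By Theorem \ref{th:main}, we must show that in every nilpotent supercuspidal support $(L,V',\sS)$, the group $L=L_\lambda$ is a torus and $V'=0$. By Theorem \ref{th:super}, $\sS$ is the extension by zero of a shifted local system on an orbit $\rO=Lv$ in the null cone of $V'$. The group $L_v$ is the centraliser of $\lambda$ in the connected group $G_v$, so it is connected. Hence the local system is constant.

Suppose that $(L,V')$ has a proper cocharacter. Then there is a proper cocharacter $\nu$ with $v\in V'_{\nu>0}$: use the Hilbert--Mumford criterion if $v\ne0$, and take any proper $\nu$ if $v=0$. The stalk of $\Res_\nu\sS$ at $0$ is a shift of $\rH^\bullet_c(\rO\cap V'_{\nu>0},\C)$. This is non-zero because the variety is non-empty, a contradiction. Thus $L$ is a torus acting trivially on $V'$, and $\dim V'=\delta(L,V')=0$.
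\end{proof}

The hypothesis holds for the space of representations of a quiver, since automorphism groups of modules are connected. For a quiver without loops, the constituents of the $\pi_{\lambda*}\C$ are Lusztig's sheaves \cite{Lus91}, and the null cone of $E$ consists of the nilpotent representations of the double quiver. In this case, Corollary \ref{co:connected} is the theorem of \cite{Fang}.

\subsection{Affine Hecke algebras with three parameters}

Let $V_1=\C^{2n}$ be the vector representation of $\Sp_{2n}$. Let $V_2=\Lambda^2V_1/\C$, viewed as the space of traceless self-adjoint endomorphisms of $V_1$, and put $\mathbb V=V_1\oplus V_1\oplus V_2$. The group $\mathbb G=\Sp_{2n}\times(\C^\times)^3$ acts on $\mathbb V$, with $(q_0,q_1,q_2)$ scaling the three summands by $q_0^{-1},q_1^{-1},q_2^{-1}$. Fix a Borel pair $(B,T)$ of $\Sp_{2n}$, let $\mathbb V^+$ be the sum of the positive weight spaces, and consider
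\[
\pi:F=\Sp_{2n}\times^B\mathbb V^+\longrightarrow\mathbb V .
\]

Kato \cite[Theorem A and \S2]{Kato} identifies $\mathbb H$ with $\C\otimes K^{\mathbb G}(F\times_{\mathbb V}F)$. For every semisimple $a\in\mathbb G$, the quotient $\mathbb H_a$ by the corresponding central character is the convolution algebra of $F^a\times_{\mathbb V^a}F^a$. By \cite[Theorem 8.6.12]{CG}, the simple $\mathbb H_a$-modules are therefore the non-zero multiplicity spaces
\[
L_\sF=\Hom\bigl(\sF,\ \textstyle\bigoplus_k\pH^k\pi^a_*\C\bigr),
\]
and these are pairwise non-isomorphic. Here $\pi^a:F^a\to\mathbb V^a$ is the restriction of $\pi$, and $\sF$ is a simple perverse sheaf.

\begin{theo}\label{th:hecke}
Let $a=(s,q_0,q_1,q_2)$ with $s\in T$ and $q_2\ne1$, and put $G=Z_{\Sp_{2n}}(s)$. Then $\sF\mapsto L_\sF$ is a bijection from the set of simple $G$-equivariant perverse sheaves on $\mathbb V^a$ with nilpotent singular support to the set of simple $\mathbb H_a$-modules, both taken up to isomorphism.
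\end{theo}

\begin{proof}
The group $G$ is connected and reductive. Put $V=\mathbb V^a$. Since $q_2\ne1$, we have $V^T=0$. The non-zero weights of $\mathbb V$ are proportional to roots of $\Sp_{2n}$. So the restrictions of $\pi^a$ to the connected components of $F^a$ are the maps $\pi_\lambda$, for $\lambda$ in the open Weyl chambers of $\Sp_{2n}$. Every regular cocharacter for $(G,V)$ can be conjugated into $T$ and perturbed into such a chamber without changing $\pi_\lambda$. By Corollary \ref{co:connected}, it remains to show that the stabiliser $H$ of a point $(v_0,v_1,x)$ of the null cone of $V$ is connected. Here $x$ is nilpotent and $sxs^{-1}=q_2x$.

We first show that a non-degenerate subspace $R\subseteq V_1$ stable under $s$ and $x$ is the sum of two isotropic subspaces stable under $s$ and $x$. Suppose $R\neq0$, and let $k\ge0$ be maximal with $x^k|_R\ne0$. Choose eigenvectors $u,u'\in R$ of $s$ with $\langle x^ku,u'\rangle\ne0$. The subspaces $\C[x]u$ and $\C[x]u'$ are stable under $s$. They are isotropic because $x$ is self-adjoint and the form is alternating. They are in perfect duality by the choice of $k$. We conclude by induction, applied to the orthogonal complement of their sum.

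Now let $g\in H$ be semisimple. Its eigenspaces are stable under $s$ and $x$, and the vectors $v_0,v_1$ lie in the eigenspace for $1$. For $c\ne\pm1$, the eigenspaces for $c$ and $c^{-1}$ form a dual pair of isotropic subspaces. By the previous paragraph, the eigenspace for $-1$ is also the sum of such a pair, stable under $s$ and $x$. Scaling each pair by $(t,t^{-1})$ defines a subtorus of $H$ which contains $g$. Thus $H^\circ$ contains all semisimple elements of $H$. It also contains all unipotent elements, so $H=H^\circ$.
\end{proof}

\end{document}
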